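\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FL}{\mathcal{F}_\ell}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\z}{\zeta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
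\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\im}{im}

\begin{document}
\title[$\ell$-Class Groups of $D_\ell$-Fields]{On the $\ell$-Class Groups of $D_\ell$-Fields with Given Quadratic Resolvent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be an odd prime and $K$ a quadratic field not contained in $\Q(\z_\ell)$. Cohen and Thorne counted the dihedral fields of degree $\ell$ with quadratic resolvent $K$. We determine the distribution of the full $\ell$-primary class groups of these fields: once genus theory has been accounted for, they obey the Cohen--Lenstra law over $\Z_\ell[\z_\ell+\z_\ell^{-1}]$. This is the dihedral analogue of Gerth's conjecture. The result is unconditional, and the error term saves a power of the logarithm.
\end{abstract}
\maketitle

\section{Introduction}

Once a family of number fields has been counted, the next question is how its class groups are distributed. The heuristics of Cohen--Lenstra \cite{CL} and Cohen--Martinet \cite{CM} predict the answer at the ``good'' primes. They do not apply to the $\ell$-part of the class group of a cyclic or dihedral field of degree $\ell$, since \emph{genus theory} then makes the $\ell$-rank grow with the number of totally ramified primes. For cyclic fields, Gerth \cite{Ger2,Ger3} proposed that the heuristics become correct after the genus theory contribution is removed. In this paper we formulate and prove the corresponding statement for dihedral fields.

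For example, consider the cubic fields of discriminant $-23n^2$, ordered by $n$, and write $\omega(n)$ for the number of primes dividing $n$. We will see that the proportion of them whose $3$-class group is exactly $(\Z/3\Z)^{\omega(n)-1}$ is
\[
\prod_{i\ge2}(1-3^{-i})=0.8401\cdots .
\]

Let $\ell$ be an odd prime and let $K$ be a quadratic field of discriminant $D$. Following Cohen and Thorne \cite{CT}, we write $\FL(K)$ for the set of degree $\ell$ fields $L$, up to isomorphism, whose Galois closure has group $D_\ell$ and contains $K$. The discriminant of such a field is $D^{(\ell-1)/2}f(L)^{\ell-1}$ for a positive integer $f(L)$, the \emph{conductor}. \emph{We assume throughout that $K\not\subset\Q(\z_\ell)$}, which is called the general case in \cite{CT}. By \cite[Section 7]{CT}, or by Cohen and Morra \cite{CMo} when $\ell=3$, there are constants $C_\ell(D)>0$ and $\delta_0=\delta_0(\ell)>0$ with
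\begin{equation}\label{eq:count}
\#\{L\in\FL(K):f(L)\le X\}=C_\ell(D)X+O(X^{1-\delta_0})\;.
\end{equation}

Set $\z=\z_\ell$ and $R=\Z_\ell[\z+\z^{-1}]$. This is a discrete valuation ring with residue field $\F_\ell$ and uniformizer $\pi=(\z-\z^{-1})^2$; for $\ell=3$ we have $R=\Z_3$ and $\pi=-3$. Although $L$ has no nontrivial automorphism, the group
\[
A(L)=\Cl(L)[\ell^\infty]
\]
is an $R$-module (see Lemma \ref{lem:sel}). Finally, let $u=1$ if $K$ is imaginary and $u=2$ if $K$ is real. Our main result is the following.

\begin{theorem}\label{thm:main}
There exists $\delta=\delta(\ell)>0$ with the following property. Let $B$ be a finite $R$-module. Among the fields $L\in\FL(K)$ with $f(L)\le X$:
\begin{enumerate}
\item the proportion with $\pi A(L)\simeq B$ is
\[
\frac{1}{|B|^u\,|\Aut_R(B)|}\prod_{i>u}(1-\ell^{-i})+O_{\ell,K,B}\bigl((\log X)^{-\delta}\bigr)\;;
\]
\item the proportion with $\dim_{\F_\ell}A(L)/\pi A(L)\ne\omega(f(L))-u$ is $O_{\ell,K}((\log X)^{-\delta})$.
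\end{enumerate}
\end{theorem}

A finite $R$-module $A$ is determined by $\pi A$ and $\dim A/\pi A$, so the two statements together give the distribution of $A(L)$ itself. Note that the answer depends on $K$ only through its signature. In particular it does not matter whether $\ell$ divides the class number of $K$.

\medskip
Bounds for the $\ell$-rank of individual dihedral fields were obtained by Gerth \cite{Ger1}, B\"olling \cite{Bol}, and Lemmermeyer \cite{Lem}, among others. The closest statistical results concern cyclic fields. There, the first layer of Gerth's conjecture was proved by Fouvry and Kl\"uners \cite{FK} for $\ell=2$ and by Klys \cite{Kly} for odd $\ell$ (under GRH if $\ell>3$). The full conjecture is due to Smith \cite{Smi0} for imaginary quadratic fields, to Koymans and Pagano \cite{KP} for odd $\ell$ under GRH, and again to Smith \cite{Smi1} unconditionally and over more general base fields.

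These results do not apply here, because dihedral extensions have density zero among the cyclic extensions of $K$. The dihedral problem also has a feature of its own. In the cyclic case the R\'edei matrix almost always has small kernel, and the higher pairings live on this kernel. For us each prime factor of $f(L)$ which is inert in $K$ adds a dimension to the kernel, which therefore has dimension about $\frac12\log\log X$.

Our proof describes $A(L)$ by the matrix of Fox derivatives of Koch's presentation \cite{Koch} of a Galois group. The use of this ``Alexander matrix'' to study class groups is due to Morishita \cite{Mor}. From Smith we take the central idea that a suitable mixed difference over a cube of primes is governed by a Frobenius element; see also \cite{KS} for a trilinear version. We depart from these works by choosing the presentation \emph{at random}. The matrix is then defined on all of the family at once, and we can estimate its Fourier coefficients by the Cauchy--Schwarz inequality, with no need to construct governing fields or to work one layer at a time.

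We stress that the resolvent is fixed. We prove nothing about the number of $D_\ell$-fields when $K$ varies, nor about the special case $K\subset\Q(\z_\ell)$.

\medskip
In Section \ref{sec:galois} we construct the random presentation and the matrix attached to a field. Section \ref{sec:prime} contains two auxiliary results: a reciprocity lemma which describes the effect of changing one ramified prime, and a large sieve inequality. These are combined in Section \ref{sec:fourier} to prove our main estimate, Theorem \ref{thm:fourier}. In Section \ref{sec:mod} we study the first digit of the matrix, and in Section \ref{sec:proof} we prove Theorem \ref{thm:main} and give some numerical consequences. Implied constants may always depend on $\ell$ and $K$.

\section{Galois Cohomology and Presentations}\label{sec:galois}

\subsection{The Selmer Groups}
For a set $S$ of rational primes, let $K_S$ be the maximal pro-$\ell$ extension of $K$ unramified outside $S$, and write $H_S=\Gal(K_S/K)$ and $G_S=\Gal(K_S/\Q)$. We fix compatible involutions $\tau$ with $G_S=H_S\rtimes\langle\tau\rangle$, and write $g^\tau=\tau g\tau$.

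Each $L\in\FL(K)$ corresponds to $\ell-1$ \emph{dihedral characters}, that is, nonzero homomorphisms $\psi:\Gal(\ov\Q/K)\to\F_\ell$ with $\psi(g^\tau)=-\psi(g)$. The conductor of $\psi$ is $f(L)\Z_K$. We have $\ell^3\nmid f(L)$, and a prime $p\ne\ell$ divides $f(L)$ at most once, and only if $p\equiv\bigl(\frac Dp\bigr)\pmod\ell$ (see \cite{CT,CMo}). Primes satisfying this congruence will be called \emph{admissible}. They are \emph{split} or \emph{inert} according to their behavior in $K$.

We set
\[
\La=\Z_\ell[\z]\;,\qquad \la=\z-\z^{-1}\;,\qquad W=\Q_\ell(\z)/\la\La\;,
\]
and denote by a bar the automorphism $\z\mapsto\z^{-1}$, with eigenspaces $W^\pm$ on $W$. Thus $\pi=\la^2$, $\La=R\oplus\la R$, and $W[\la]=W^+[\pi]=\F_\ell$, and multiplication by $\la$ is an isomorphism from $W^-$ to $W^+$. Given $\psi$, we let $g\in\Gal(\ov\Q/K)$ act on $W$ by $\z^{2\psi(g)}$, and $\tau$ by the bar.

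\begin{definition}
Let $\Sel(\psi)\subset H^1(\Q,W)$ be the $R$-module of classes which are trivial on every inertia group. Let $\Sel_0(\psi)$ be the submodule of those which are also trivial on the decomposition groups at the primes dividing $f(L)$.
\end{definition}

\begin{lemma}\label{lem:sel}
The Pontryagin dual of $\Sel(\psi)$ is $A(L)$.
\end{lemma}

\begin{proof}
The permutation module attached to $L$ is $P=\Z_\ell[T]/(T^\ell-1)$, with $\tau$ inverting $T$. The substitution $T\mapsto\z$ identifies its augmentation ideal with $\la\La$, whence an exact sequence
\[
0\longrightarrow W\longrightarrow P\otimes\Q_\ell/\Z_\ell\longrightarrow\Q_\ell/\Z_\ell\longrightarrow0\;.
\]
The last map is already surjective on the multiples of $\sum_iT^i$, which are invariant. Hence the first map is injective on $H^1$, for every subgroup of the Galois group. By Shapiro's lemma, $\Sel(\psi)$ is therefore the group of unramified characters in $H^1(L,\Q_\ell/\Z_\ell)$ with trivial image in $H^1(\Q,\Q_\ell/\Z_\ell)$. This image is unramified, so it is always trivial.
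\end{proof}

This defines the $R$-module structure of $A(L)$. Replacing $\psi$ by a multiple twists it by an automorphism of $R$, which does not change its isomorphism class.

\subsection{Markings}
For a prime $\q$ of $K$, let $\Gamma_\q$ be the Galois group of the maximal pro-$\ell$ extension of $K_\q$. It has a minimal system of generators $g_{\q,0},\dots,g_{\q,d_\q}$, where $g_{\q,0}$ is a Frobenius element and the others normally generate the inertia group. If $\q$ lies above an admissible prime then $d_\q=1$.

We fix a finite set $S_0$ containing the primes dividing $\ell D$, large enough that an element of $K^*$ which generates the $\ell$th power of an ideal and is an $\ell$th power locally above $S_0$ is an $\ell$th power. The following is \cite[Chapter 6 and Theorems 11.3 and 11.8]{Koch}, taking into account that $\z\notin K$.

\begin{proposition}[Shafarevich, Koch]\label{prop:koch}
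For finite $S\supset S_0$, the minimal number of generators of $H_S$ is $\sum_{\q\mid S}d_\q-(u-1)$. In a minimal presentation of $H_S$, the relations are normally generated by those of the groups $\Gamma_\q$ for $\q$ above $S$, written in any lifts of the $g_{\q,i}$.
\end{proposition}

Let $\PP$ consist of $S_0$ and the admissible primes up to $X$. Fix a minimal system of generators of $H_{S_0}$, each of which is fixed or inverted by $\tau$. For each $p\in\PP\setminus S_0$ fix a decomposition group in $G_\PP$, a generator $x$ of its inertia group, and a Frobenius element $\varphi$ in it.

\begin{definition}\label{def:marking}
A \emph{marking} is obtained by making the following choices, uniformly at random and independently for the different generators and primes.
\begin{enumerate}[(a)]
\item Lift the generators of $H_{S_0}$ to elements $z_i\in H_\PP$, again fixed or inverted by $\tau$.
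\item For $p\in\PP\setminus S_0$ choose $n\in\Z_\ell^*$ and $g\in G_\PP$, and set $x_p=gx^ng^{-1}$ and $\varphi_p=g\varphi g^{-1}$. If $p$ is inert, we only allow those $g$ for which the component of order $2$ of $\varphi_p$ is $\tau$, so that $x_p^\tau=x_p^{-1}$.
\end{enumerate}
Let $F$ be the free pro-$\ell$ group whose basis consists of symbols $z_i$, $x_p$, and (for split $p$) $x_p^\tau$, with the evident action of $\tau$ and the evident equivariant map $\theta:F\to H_\PP$.
\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item For split $p$ choose a lift $y_p\in F$ of $\varphi_p$. For inert $p$ choose a $\tau$-fixed lift $y_p\in F$ of $\varphi_p^2$.
\end{enumerate}
We write $\E$ for the expectation over markings.
\end{definition}

Here ``uniformly'' means uniformly in each finite quotient. This is consistent: as $\ell$ is odd, an equivariant surjection of finite $\ell$-groups induces surjections with fibers of equal size on the fixed elements, and also on the inverted elements.

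For $S_0\subset S\subset\PP$, let $F_S$ be obtained from $F$ by killing the basis elements attached to the primes outside $S$. Then $\theta$ induces a surjection $F_S\to H_S$, which is a minimal presentation by Proposition \ref{prop:koch}. For $p\notin S_0$ we use $(y_p,x_p)$ as lifts of the local generators $(g_{\q,0},g_{\q,1})$, and $(y_p^\tau,x_p^\tau)$ at the conjugate prime if $p$ is split. Above $S_0$ we choose lifts in any measurable way, such that $\tau$ exchanges those at two conjugate primes, and fixes or inverts those at a nonsplit prime. (In the latter case $g_{\q,0}$ is fixed.) From now on $g_{\q,i}$ denotes the lift.

\subsection{The Matrix of a Field}
Let $\psi$ be a dihedral character unramified outside $S$, viewed on $F_S$. For $a\in\F_\ell$ write $[a]=(\z^a-\z^{-a})/\la\in R$, so that $[a]\equiv a\pmod\pi$. It is convenient to call \emph{cocycle} a continuous map $c$ from $F_S$ to $\La$ or $W$ such that
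\[
c(gh)=\z^{-\psi(h)}c(g)+\z^{\psi(g)}c(h)\;,
\]
which means that $\z^{\psi(g)}c(g)$ is a cocycle in the usual sense. The values of $c$ on the basis can be prescribed freely and determine it. The coboundaries in $W$ are the maps $g\mapsto[\psi(g)]w$. We have $c(g^{-1})=-c(g)$ and
\begin{equation}\label{eq:comm}
c(ghg^{-1}h^{-1})=\la\z^{\psi(gh)}\bigl([\psi(g)]c(h)-[\psi(h)]c(g)\bigr)\;.
\end{equation}

To each $\q$ above $S$ we attach $d_\q$ linear forms in $c$. If $\psi$ is unramified at $\q$, they are $c(g_{\q,i})$ for $i\ge1$. Otherwise we number the generators (compatibly with $\tau$) so that $\psi(g_{\q,1})\ne0$, and they are
\begin{equation}\label{eq:row}
c(g_{\q,i})-\frac{[\psi(g_{\q,i})]}{[\psi(g_{\q,1})]}\,c(g_{\q,1})\qquad(i\ne1)\;.
\end{equation}

Whenever two values of $c$ on the basis, or two of these forms, are exchanged by $\tau$, we replace them by their half-sum and half-difference, with signs $+$ and $-$ respectively. The remaining values and forms have sign $+$ or $-$ according as $\tau$ fixes or inverts the corresponding generator.

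\begin{definition}
Let $M=(M_{ij})_{i\in I,j\in J}$ be the matrix over $\La$ which expresses the forms in terms of the values, and let $\eps_i$, $\eps_j$ be the signs of its rows and columns. Let $v_\psi$ be the vector of values of the cocycle $g\mapsto[\psi(g)]$.
\end{definition}

The map $g\mapsto\ov{c(g^\tau)}$ is a cocycle whenever $c$ is. It follows that $\ov{M_{ij}}=\eps_i\eps_jM_{ij}$, and we call any matrix over $\La$ or $W$ with this property \emph{graded}. Thus $M$ maps $W_J=\bigoplus_jW^{\eps_j}$ to $W_I=\bigoplus_iW^{\eps_i}$, and its kernel and image will refer to this map. The vector $v_\psi$ is supported on the minus columns, and $Mv_\psi=0$. By Proposition \ref{prop:koch},
\begin{equation}\label{eq:size}
|I|=|J|-1+u\;.
\end{equation}

Each prime dividing $f(L)$ has one plus row coming from $g_{\q,0}$. Let $U\subset W_I$ be the sum of the groups $W[\la]$ over these rows, so that $\dim U=\omega(f(L))$.

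\begin{proposition}\label{prop:matrix}
We have
\[
\Sel_0(\psi)=\ker M/W^-v_\psi\qquad\text{and}\qquad\Sel(\psi)=M^{-1}(U)/W^-v_\psi\;.
\]
\end{proposition}

\begin{proof}
The module $W_J$ consists of the cocycles on $F_S$ with $c(g^\tau)=\ov{c(g)}$, and $W^-v_\psi$ of the coboundaries among them. Since $H^1(G_S,W)=H^1(H_S,W)^\tau$, it remains to see which of them factor through $H_S$ and satisfy the local conditions.

If $\psi$ is unramified at $\q$, the forms at $\q$ vanish exactly when $c$ is zero on the normal closure of the $g_{\q,i}$, $i\ge1$, in the local free group. If $\psi$ is ramified at $\q$, they vanish exactly when $c$ is a coboundary on this free group. In the ramified case the inertia invariants of $W$ are $W[\la]$, with trivial action, so the classes trivial on inertia are represented by the unramified homomorphisms to $W[\la]$. Adding such a homomorphism to $c$ changes only the form with $i=0$, by an arbitrary element of $W[\la]$.

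In each of these cases $c$ vanishes on the relations of $\Gamma_\q$. By Proposition \ref{prop:koch}, any $c\in M^{-1}(U)$ thus factors through $H_S$, and the result follows.
\end{proof}

\section{Varying One Prime}\label{sec:prime}

\subsection{A Reciprocity Lemma}\label{ss:rec}
Fix $k\ge0$ and a finite set $S\supset S_0$, and denote by $H^{(n)}$ the Zassenhaus filtration of a pro-$\ell$ group $H$. We use the following notation.
\begin{itemize}
\item $G_S^\flat=G_S/H_S^{(k+2)}$, and $K_1$ is the fixed field of $H_S^{(k+1)}$.
\item $E_1$ is obtained from $K_1(\z)$ by adjoining the $\ell$th roots of all elements of $K_1^*$ whose valuations outside $S$ are divisible by $\ell$.
\item $E$ is the compositum of $E_1$ and the fixed field of $H_S^{(k+2)}$.
\item For an admissible $p\notin S$, the group $G_p^\flat$ is the quotient of $G_{S\cup\{p\}}$ by $H_{S\cup\{p\}}^{(k+2)}$ and by the Frattini subgroup of the group generated by all inertia groups above $p$.
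\end{itemize}
The kernel $N_p$ of $G_p^\flat\to G_S^\flat$ is a finite $\F_\ell[\Gal(K_1/\Q)]$-module, generated by an inertia element at $p$.

Since $\z\notin K$, the group $\Gal(K_1(\z)/K_1)$ acts on $\Gal(E_1/K_1(\z))$ through a nontrivial group of scalars. In particular $\Gal(E_1/K_1)$ has no quotient of order $\ell$, so that
\begin{equation}\label{eq:fiber}
\Gal(E/\Q)=G_S^\flat\times_{\Gal(K_1/\Q)}\Gal(E_1/\Q)\;.
\end{equation}

\begin{lemma}\label{lem:rec}
Let $p,p'\notin S$ be admissible, and let $w,w'$ be places of $\ov\Q$ above them with the same Frobenius in $\Gal(E_1/\Q)$. Let $x,x'$ be inertia elements at $w,w'$ corresponding to the same generator of $\Z_\ell(1)$. Then there is an isomorphism $G_{p'}^\flat\to G_p^\flat$ over $G_S^\flat$ which sends $x'$ to $x$ and $\tau$ to $\tau$, and which for each $q\in S$ respects the maps from $\Gal(\ov\Q_q/\Q_q)$ up to conjugation by $N_p$.
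\end{lemma}

\begin{proof}
Let $\rho:\Gal(\ov\Q/\Q)\to G_p^\flat$ be the projection and $n=\rho(x)\in N_p$. The two Frobenius elements act in the same way on $N_p$ and on $\mu_\ell$. Hence there are local classes with values in $N_p$, at $p$ and at $p'$, which take $x$ to $-n$ and $x'$ to $n$ respectively. (If $p=p'$ we add them.)

Let $\alpha$ be a cocycle with values in $\mathrm{Hom}(N_p,\mu_\ell)$, unramified outside $S$. By Kummer theory over $K_1$ it factors through $\Gal(E_1/\Q)$. Its local pairings with our two classes are computed from $\alpha(\mathrm{Frob}_w)(-n)$ and $\alpha(\mathrm{Frob}_{w'})(n)$ by the same formula, so their sum is zero. By Poitou--Tate duality \cite[Section 8.6]{NSW} there is a global cocycle $b$ with these two components, which is locally a coboundary at $S$ and is unramified elsewhere.

The homomorphism $g\mapsto b(g)\rho(g)$ agrees with $\rho$ modulo $N_p$, is unramified outside $S\cup\{p'\}$, and sends $x'$ to $n$. It therefore factors through a surjection $G_{p'}^\flat\to G_p^\flat$, with the required behavior at $S$. By symmetry the two groups have the same order, so this is an isomorphism. Conjugating it by a suitable element of the abelian group $N_p$, we may assume that it preserves $\tau$.
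\end{proof}

\subsection{A Large Sieve Inequality}
From now on $X$ is large, and we set
\[
\LL=\log\log X\;,\qquad Z=\exp(\LL^4)\;.
\]
The next lemma replaces an effective Chebotarev theorem. The argument is a standard one; compare \cite{DK}. For an Artin character $\rho$, we write $\rho(p)$ for its value at Frobenius, with $\rho(p)=0$ if $p$ is ramified.

\begin{lemma}\label{lem:sieve}
For each $d$ there exists $\eta>0$ with the following property. Let $Z\le P,Q\le X$, and let $C$ be a set of primes in $[P,2P]$. Consider at most $Q^d$ distinct irreducible Artin characters of $\Gal(\ov\Q/\Q)$, each with supersolvable image, degree at most $d$, and conductor at most $Q^d$. Then all but $O_d(Q^{1/2})$ of them satisfy
\[
\Bigl|\sum_{p\in C}\rho(p)\Bigr|\le PZ^{-\eta}\;.
\]
\end{lemma}

\begin{proof}
Redefine $\rho(p)=0$ for $p\le(2d)^4$, and extend $\rho$ to a completely multiplicative function. The series $\sum\rho(n)\ov{\rho'(n)}n^{-s}$ is $L(s,\rho\otimes\ov{\rho'})$ times an Euler product which is holomorphic and $\ll Q^{O_d(1)}$ for $\Re(s)\ge3/4$. Supersolvable groups are monomial, so this $L$-function is a product of Hecke $L$-functions, entire if $\rho\ne\rho'$. By the convexity bound, for some $A=A(d)$ we have
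\[
\sum_n\rho(n)\ov{\rho'(n)}\exp(-n/N)\ll Q^AN^{3/4}\qquad(\rho\ne\rho')\;.
\]
For $\rho=\rho'$ the sum is trivially $\ll N(\log N)^{d^2}$. Put $A'=4(A+d)$. By duality, for $N\ge Q^{A'}$ we obtain
\[
\sum_\rho\Bigl|\sum_{n\le N}a_n\rho(n)\Bigr|^2\ll N(\log N)^{d^2}\sum_n|a_n|^2\;.
\]
Apply this to $(\sum_{p\in C}\rho(p))^h$, where $h$ is minimal with $P^h\ge Q^{A'}$. Here $N=(2P)^h$, $\sum|a_n|^2\le h!P^h$, and $h\le\log N\ll\log X$. The number of exceptions is thus
\[
\ll(\log X)^{d^2}(2h)^hZ^{2\eta h}\ll Z^{4\eta h}\;.
\]
Since $Z^h\le QP^{h-1}\le Q^{A'+1}$, we may take $\eta=1/(8A'+8)$.
\end{proof}

\section{The Fourier Coefficients}\label{sec:fourier}

\subsection{Boxes}
A prime is \emph{large} if it exceeds $Z$, and \emph{small} otherwise. Divide $(Z,\infty)$ into consecutive intervals $(P,P(1+1/\log X)]$. A \emph{cell} is the set of split, or of inert, admissible primes in one of these intervals. By the prime number theorem in progressions, a cell with $P\le X$ has $\gg P/(\log X)^2$ elements.

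\begin{definition}\label{def:box}
A \emph{box} consists of an integer $f_0$, of the shape allowed for a conductor and without large prime factors, and a set of distinct cells $C_1,\dots,C_r$, such that $f_0\prod_a\max C_a\le X$. Writing $s$ and $t$ for the numbers of split and inert cells, we require that
\begin{equation}\label{eq:regular}
s,t\ge\LL/3\;,\qquad r\le2\LL\;,\qquad\omega(f_0)\le\LL/(100\log\ell)\;.
\end{equation}
The \emph{size} of the box is $V=\prod_a|C_a|$. A field lies in the box if its conductor is $f_0p_1\cdots p_r$ for some $\bp=(p_a)\in\prod_aC_a$.
\end{definition}

For such a field we take $S$ to consist of $S_0$ and the primes dividing the conductor. Calling $1,\dots,r$ the \emph{positions}, we may identify the sets $I$, and the sets $J$, for all $\bp$. A split position has one row and one column of each sign. An inert position has one plus row and one minus column. The other rows and columns are called small. If $m$ is the larger of their two numbers, then $m\le2\omega(f_0)+O(1)$ and so
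\begin{equation}\label{eq:m}
\ell^m\ll(\log X)^{1/50}\;.
\end{equation}

A \emph{pattern} consists of two lists: the values of $\psi$ on the basis of $F_S$, and its values on the $g_{\q,i}$ at the small primes. We only allow lists which satisfy $\psi(g^\tau)=-\psi(g)$, are nonzero on the $x_p$, and give conductor $f_0$ at the small primes. There are $\exp(O(\LL))$ patterns.

Given a marking and $\bp$, the first list defines a dihedral character $\psi$. Let $\kappa(\bp)$ be $1$ if $\psi$ agrees with the second list, and $0$ otherwise. As the pattern and $\bp$ vary with $\kappa(\bp)=1$, we obtain each character of each field of the box exactly once. We define $M(\bp)$ for \emph{every} $\bp$, by reading the forms at the small primes, including the coefficients in \eqref{eq:row}, from the second list. To a box and a pattern we attach the measure $\mu$ on graded matrices given by
\[
\mu(\Phi)=\E\sum_{\bp}\kappa(\bp)\,\Phi(M(\bp))\;.
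\]

Fix a character $e:W\to\mathbb{C}^*$ with $e(\ov w)=e(w)$ which is nontrivial on $W[\la]$. The characters of the group of graded matrices over $\La$ are the functions
\[
e_\Xi(M)=e\Bigl(\sum_{i,j}M_{ij}\Xi_{ij}\Bigr)\;,
\]
where $\Xi$ is a graded matrix over $W$. We say that a vector $v\in\F_\ell^J$ is \emph{flat} on a set of positions if, on the columns at these positions, it agrees with a multiple of $v_\psi\bmod\la$.

\begin{theorem}\label{thm:fourier}
For each $k\ge0$ there exists $\eta>0$ with the following property. Let $\Xi$ be graded with $\la^{k+1}\Xi=0$. Suppose that, for some position $a$, one of the rows of $\la^k\Xi\in\F_\ell^{I\times J}$ at $a$ is not flat on the set of positions different from $a$. Then
\[
\mu(e_\Xi)\ll_k VZ^{-\eta}\;.
\]
\end{theorem}

The rest of this section is devoted to the proof, in which constants may depend on $k$.

\subsection{Reduction to Cubes}
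Regard each row of $\Xi$ as the vector of values of a cocycle. Then $\sum M_{ij}\Xi_{ij}$ is the sum over $i$ of the $i$th form evaluated on the $i$th cocycle. Let $c_a$ be the sum of the (one or two) cocycles at the position $a$. Since $\Xi$ is graded and $e(\ov w)=e(w)$, this position contributes to $e_\Xi(M(\bp))$ the factor
\begin{equation}\label{eq:factor}
e\Bigl(c_a(y_{p_a})-\frac{[\psi(y_{p_a})]}{[\psi(x_{p_a})]}\,c_a(x_{p_a})\Bigr)\;.
\end{equation}

Number the positions so that the hypothesis holds with $a=1$, and put $\wt c=\la^kc_1$. If there are two rows of $\la^k\Xi$ at this position, they are supported on columns of opposite signs, so their sum $\wt c$ is not flat on $\{2,\dots,r\}$ either. Thus $\wt c(b)/\psi(b)$ is not constant as $b$ ranges over the basis elements at these positions. After renumbering, we find basis elements $b_a$ at the positions $a=2,\dots,k+2$ such that
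\begin{equation}\label{eq:witness}
\frac{\wt c(b_2)}{\psi(b_2)}\ne\frac{\wt c(b_3)}{\psi(b_3)}\quad\text{if }k\ge1\;,\qquad
\frac{\wt c(b_2)}{\psi(b_2)}\ne\frac{\wt c(x_{p_1})}{\psi(x_{p_1})}\quad\text{if }k=0\;.
\end{equation}
We call $1,\dots,k+2$ the \emph{directions}. A \emph{cube} is a choice of two distinct primes $p_a,p_a'\in C_a$ in each direction, and a \emph{vertex} is a choice of one prime from each pair.

For a fixed marking and a fixed $g\in F$, the value $\psi(g)$ is a sum of functions of the individual $p_a$. Hence $\kappa(\bp)$ is an average of products of functions of one variable, each of modulus $1$. These are removed by applying the Cauchy--Schwarz inequality once in each direction (the Gowers box norm inequality, see \cite[Appendix B]{GT}). With H\"older's inequality for the remaining variables, we obtain
\begin{equation}\label{eq:box}
\bigl(|\mu(e_\Xi)|/V\bigr)^{2^{k+2}}\le\bigl|\operatorname{avg}\,\E\,e(\Theta)\bigr|+O(Z^{-1/2})\;.
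\end{equation}
Here the average is over the cubes and over the primes at the other positions, and $e(\Theta)$ is the alternating product of $e_\Xi(M(\bp))$ over the vertices.

\begin{lemma}\label{lem:diff}
For each cube there are functions $L_a:F\to\F_\ell$, independent of the marking, such that we may take
\[
\Theta=\sum_{a=1}^{k+2}\bigl(L_a(y_{p_a})-L_a(y_{p_a'})\bigr)\;.
\]
They are the same for all cubes, up to the names of the basis elements, and have the following properties.
\begin{enumerate}
\item $L_a$ factors through the quotient of $F$ in which we kill $F^{(k+2)}$, all basis elements except those of the primes $p_{a'},p'_{a'}$ in directions $a'\ne a$, and, for each such direction, the Frattini subgroup of the normal closure of its basis elements.
\item Attach each $b_a$ to the prime $p_a$, and let $\gamma=[b_{k+2},[\dots,[b_3,b_2]\dots]]$, with $\gamma=b_2$ if $k=0$. Then $L_1(\gamma)\ne0$, and $L_1(yg)=L_1(y)+L_1(g)$ for all $y\in F$ and $g\in\langle\gamma,\gamma^\tau\rangle$. If the position $1$ is inert then $L_1(\gamma^\tau)=L_1(\gamma)$.
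\end{enumerate}
\end{lemma}

\begin{proof}
At each vertex we regard $\psi$ and the cocycles as functions on $F$, vanishing on the basis elements of the absent primes. Introduce variables $T_b,U_b$ for the basis elements $b$, and let
\[
g\longmapsto\begin{pmatrix}T(g)&U(g)\\0&T(g)^{-1}\end{pmatrix}
\]
be the homomorphism with $T(b)=1+T_b$ and $U(b)=U_b$. Its entries are power series over $\Z_\ell$, and $U(g)$ is linear in the $U_b$. The substitution $T_b=\z^{\psi(b)}-1$, $U_b=c(b)$ turns $U(g)$ into $c(g)$, and $T(g)-T(g)^{-1}$ into $\la[\psi(g)]$.

An alternating sum over $n$ directions kills every monomial which does not contain a variable from each of them. Each $T_b$ becomes a multiple of $\la$, and $\la^{k+1}$ kills $\Xi$. So the alternating sum over all $k+2$ directions kills $c(g)$, and also $[\psi(g)]w$ for $\la^{k+1}w=0$, whenever $g$ is fixed. This disposes of the rows outside the directions.

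For a direction $a$, let $L_a(y)$ be the alternating sum, over the $k+1$ other directions, of the argument of \eqref{eq:factor} with $y$ in place of $y_{p_a}$. The only monomials which survive are products of exactly one variable from each of these directions, and only their coefficients modulo $\ell$ matter. In particular $L_a$ is the same for $p_a$ and $p_a'$, giving the formula for $\Theta$. To compute these coefficients we may reduce modulo $\ell$, set the other variables to zero, and set to zero all products of two variables from the same direction. The resulting homomorphism kills the subgroups listed in (1).

For $k=0$, the function $L_1$ is a homomorphism and $L_1(b_2)\neq0$ by \eqref{eq:witness}. For $k\ge1$ we have $\psi(g)=0$ and $\la c_1(g)=0$ on $\langle\gamma,\gamma^\tau\rangle$ by \eqref{eq:comm}, which gives the additivity. By \eqref{eq:comm} again, $c_1(\gamma)$ vanishes at the vertices which omit one of $p_2,\dots,p_{k+2}$, and at the others it equals
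\[
\psi(b_{k+2})\cdots\psi(b_4)\bigl(\psi(b_3)\wt c(b_2)-\psi(b_2)\wt c(b_3)\bigr)\ne0\;.
\]
Finally, at an inert position we have $c_1(g^\tau)=\ov{c_1(g)}$, and the bar is trivial on $W[\la]$. (For $k=0$ this also forces $c_1(x_{p_1})=0$.) Hence $L_1(\gamma^\tau)=L_1(\gamma)$.
\end{proof}

\subsection{Summation over One Prime}
Fix all the primes of the cube other than $p=p_1$. Let $S$ consist of these $2k+3$ primes and $S_0$, and use the notation of Section \ref{ss:rec}. Define quotients $F_S^\flat$ of $F_S$ and $F_p^\flat$ of $F_{S\cup\{p\}}$ in the same way as $G_S^\flat$ and $G_p^\flat$. We identify the groups $F_p^\flat$ for different $p$. The marking induces maps
\[
\theta_p:F_p^\flat\to G_p^\flat\;,\qquad\theta_S:F_S^\flat\to G_S^\flat\;,
\]
whose kernels are the images of $\ker\theta$. \emph{We condition on $\theta_S$}, and denote by $h(p)$ the conditional expectation of $e(\Theta)$.

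Let $\Delta_0=\langle\gamma,\gamma^\tau\rangle\subset F_S^\flat$, a central elementary abelian subgroup. Its image under $\theta_S$ acts trivially on $K_1$, so by \eqref{eq:fiber} the group $\Delta=\theta_S(\Delta_0)\times\{1\}$ is a normal subgroup of $\Gal(E/\Q)$.

\begin{lemma}\label{lem:class}
There is a class function $h$ on $\Gal(E/\Q)$, with $|h|\le1$, such that $h(p)=h(\mathrm{Frob}_p)$. Every irreducible character occurring in $h$ is ramified at $p_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:diff}(1), $\Theta$ is a fixed function of the images of the $y_q$ in $F_p^\flat$, for $q\in S\setminus S_0$, and of the image of $y_p$ in $F_S^\flat$. The latter enters only through the term $L_1(y_p)$. The joint law of $\theta_p$ and these images is obtained by carrying out Definition \ref{def:marking} in the finite groups $G_p^\flat$ and $F_p^\flat$. It therefore depends only on the following data:
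\begin{enumerate}[(i)]
\item the group $G_p^\flat$ with $\tau$ and the map to $G_S^\flat$, the local homomorphisms at $S$ up to conjugacy, and an inertia generator $x$ at a place $w$ above $p$;
\item the Frobenius element $\varphi\in G_S^\flat$ of $w$.
\end{enumerate}
This description defines $h(p)$ for every admissible $p\notin S$ of the same splitting type as $C_1$, of any size, and the result does not depend on $w$. By Lemma \ref{lem:rec}, the data (i) depend only on the Frobenius of $w$ in $\Gal(E_1/\Q)$. By the Chebotarev theorem we thus obtain a class function on the elements of $\Gal(E/\Q)$ with the appropriate restriction to $K(\z)$. We extend it by zero.

Now multiply the Frobenius of $w$ by $(\theta_S(g),1)$, with $g\in\Delta_0$. This leaves (i) unchanged and multiplies $\varphi$ by $\theta_S(g)$. In the split case, the effect is to multiply $y_p$ by $g$ or $g^\tau$, according to the conjugating element in Definition \ref{def:marking}(b). In the inert case we only use the $\tau$-fixed $g$; then the component of order $2$ of $\varphi$ is unchanged, and $y_p$ is multiplied by $g^2$. By Lemma \ref{lem:diff}(2), in both cases $e(\Theta)$ is multiplied by a nontrivial character evaluated at $g$, since $L_1(\gamma\gamma^\tau)=2L_1(\gamma)\neq0$ in the inert case. Averaging over $g$, we see that $h$ sums to zero on each coset of $\Delta$. So no irreducible character occurring in $h$ is trivial on $\Delta$.

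It remains to show that $\Delta$ lies in the normal subgroup $N$ of $\Gal(E/\Q)$ generated by inertia at $p_2$. Lift each $\theta_S(b_a)$ to an inertia element and form the commutator defining $\gamma$. We obtain an element $(\theta_S(\gamma),\beta)\in N$ with $\beta\in\Gal(E_1/K_1(\z))$. Conjugating by a suitable element of $\{1\}\times\Gal(E_1/K_1)$ gives $(\theta_S(\gamma),\beta^n)\in N$ for some $n\not\equiv1\pmod\ell$. Hence $(\theta_S(\gamma),1)\in N$, and $\Delta\subset N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
The Galois group of the maximal pro-$\ell$ extension of $K(\z)$ unramified outside a set of $O(1)$ primes has $O(1)$ generators. It follows that $[E:\Q]=O(1)$. It also follows that, as $S$ varies, only $O(1)$ irreducible characters of the groups $\Gal(E/\Q)$ have a given set of ramified primes. Each $\Gal(E/\Q)$ is supersolvable, since it has a normal $\ell$-subgroup with abelian quotient of exponent dividing $\ell-1$.

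For a direction $a$, put $Q=\min C_a$, and consider all of these characters whose largest ramified prime lies in $C_a$. Their number and their conductors are $Q^{O(1)}$. By Lemma \ref{lem:sieve} with $C=C_1$, all but $O(Q^{1/2})$ of them have average $O(Z^{-\eta})$ on $C_1$, for some $\eta>0$. Mark the largest ramified prime of each exception. The proportion of sets $S$ containing a marked prime is $O(Z^{-1/3})$.

For any other $S$ and any $\theta_S$, Lemma \ref{lem:class} shows that $h$ is a combination of $O(1)$ nonexceptional characters with bounded coefficients. So the average of $h(p)$ over $p\in C_1\setminus\{p_1'\}$ is $O(Z^{-\eta})$. Inserting this in \eqref{eq:box} and decreasing $\eta$ proves the theorem.
\end{proof}

\begin{remark}\label{rk:neg}
The sizes $V$ of all boxes add up to at most $X$, and $Z=\exp(\LL^4)$. An error of $\exp(O(\LL^2))VZ^{-\eta}$ for each box and pattern therefore contributes $O(X/\log X)$ in total. We call such errors \emph{negligible}.
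\end{remark}

\section{Study of the Matrix Modulo $\la$}\label{sec:mod}

In what follows $\delta$ denotes a positive constant depending only on $\ell$, which may decrease from one line to the next.

Given $f_0$, let $S_1$ consist of $S_0$ and the primes dividing $f_0$. Let $\mathcal E(f_0)$ be the set of cyclic degree $\ell$ extensions of $K(\z)$ which either come from a nonzero character $H_{S_1}\to\F_\ell$, or are generated by $\alpha^{1/\ell}$ for some $\alpha\in K^*\setminus K^{*\ell}$ whose valuations outside $S_1$ are divisible by $\ell$. There are $O(\ell^{2\omega(f_0)})$ of these.

\begin{lemma}\label{lem:typical}
With $O(X(\log X)^{-\delta})$ exceptions, the fields with $f(L)\le X$ lie in a box and satisfy the following condition:
\begin{itemize}
\item[$(*)$] no extension in $\mathcal E(f_0)$ is split at all the primes above the large split prime factors of $f(L)$.
\end{itemize}
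\end{lemma}

\begin{proof}
By Proposition \ref{prop:koch} there are $O((\ell-1)^{\omega(f)})$ fields of conductor $f$. We use the bound \cite[Theorem 01]{HT}
\begin{equation}\label{eq:HT}
\sum_{n\le Y}g(n)\ll\frac{Y}{\log Y}\exp\Bigl(\sum_{p\le Y}\frac{g(p)}p\Bigr)\;,
\end{equation}
valid for multiplicative $g\ge0$ supported on squarefree integers and bounded on primes. The split and the inert admissible primes each have density $1/(2(\ell-1))$. Taking $g(p)=\ell-1$ on admissible primes, multiplied by a suitable constant on the primes being counted, we see that \eqref{eq:regular} fails for $O(X(\log X)^{-\delta})$ fields. As $\sum1/p\ll1/\log X$ over a cell, $O(X\LL/\log X)$ fields have two primes in one cell. The remaining fields lie in a box unless $f(L)>X(1+1/\log X)^{-2\LL}$, and by \eqref{eq:count} this excludes $O(X\LL/\log X)$ more.

Fix $f_0$, which is $\ll\exp(\LL^5)$, and an extension in $\mathcal E(f_0)$, with Hecke character $\xi$. For $\ell\nmid j$ and $\sigma>1$ we have $|L(\sigma,\xi^j)|\ll(\log 2f_0)^{O(1)}$. The split admissible primes are those which split completely in $K(\z)$. Taking the logarithm of $\prod_{j\bmod\ell}L(1+1/\log X,\xi^j)$, we see that those $p\le X$ which split completely in the extension satisfy
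\[
\sum_p\frac{\ell-1}p\le\frac{\LL}{2\ell}+O(\log\LL)\;.
\]
By \eqref{eq:HT}, this extension violates $(*)$ for at most $Xf_0^{-1}(\ell-1)^{\omega(f_0)}(\log X)^{-1/3+o(1)}$ fields. Summing over the extensions costs a factor $O((\log X)^{1/50})$, and summing over $f_0$ a factor $\LL^{O(1)}$.
\end{proof}

The reduction $\wt M$ of a graded matrix modulo $\la$ consists of a \emph{plus block} and a \emph{minus block}, the entries with $\eps_i\ne\eps_j$ being zero. Up to small rows and columns, these blocks have sizes $(s+t)\times s$ and $s\times(s+t)$.

\begin{definition}\label{def:good}
We say that $\wt M$ is \emph{good} if:
\begin{enumerate}[(a)]
\item the plus block is injective and the minus block is surjective;
\item no nonzero vector in the left kernel is supported on the small rows;
\item a vector in the right kernel which is flat on all positions but one is a multiple of $v_\psi$.
\end{enumerate}
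\end{definition}

\begin{proposition}\label{prop:good}
The sum over all boxes and patterns of $\mu(\wt M\text{ is not good})$ is $O(X(\log X)^{-\delta})$.
\end{proposition}

\begin{proof}
We first show that under $(*)$ neither kernel has a nonzero vector with only small coordinates. Such a vector in the right kernel is a nonzero character of $H_{S_1}$, and the rows \eqref{eq:row} say that it vanishes on the Frobenius elements at the large primes of $f(L)$. This contradicts $(*)$.

Modulo $\la$, the forms at $\q$ are evaluations at independent elements of $\Gamma_\q^{\rm ab}/\ell=K_\q^*/K_\q^{*\ell}$. So such a vector in the left kernel gives a nontrivial element of $\prod_{\q\mid S_1}K_\q^*/K_\q^{*\ell}$ which is killed by every character $H_S\to\F_\ell$. By class field theory it is the image of some $\alpha\in K^*$ which is an $\ell$th power at the large primes of $f(L)$ and has valuations divisible by $\ell$ outside $S$. This again contradicts $(*)$.

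For the other vectors we use Theorem \ref{thm:fourier} with $k=0$. Let $v\in\F_\ell^J$ be supported on columns of one sign, and not flat on the set of all positions. There are two positions on which it is already not flat. For each nonzero $w\in\F_\ell^I$ of the same sign, supported at the other positions, the theorem applies to $\Xi=(w_iv_j)$. Averaging over $w$ gives, up to negligible errors,
\[
\mu(\wt Mv=0)\le\begin{cases}\ell^{2-s-t}\mu(1)&\text{if $v$ has sign $+$\;,}\\ \ell^{2-s}\mu(1)&\text{if $v$ has sign $-$\;.}\end{cases}
\]
Similarly, let $w$ have sign $-$ and be nonzero at a position $a$. Fix another position $a'$, and average over the $v$ of sign $-$ supported at the positions other than $a$ and $a'$. This gives $\mu(w\wt M=0)\le\ell^{2-s-t}\mu(1)$, up to a negligible error.

Assuming $(*)$, condition (b) holds. If (a) fails, one of at most $2\ell^{s+m}$ vectors, each of probability at most $\ell^{2-s-t}$, lies in a kernel. If (a) holds and (c) fails, subtract a multiple of $v_\psi$: the right kernel then contains a vector of sign $-$ which is nonzero at exactly one position. There are at most $r\ell^{m+1}$ of these, each of probability at most $\ell^{2-s}$. By \eqref{eq:regular} and \eqref{eq:m} the total probability is $O((\log X)^{-1/4})$, and we conclude by Lemma \ref{lem:typical}.
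\end{proof}

The next result separates genus theory from the rest of the class group.

\begin{proposition}\label{prop:genus}
If the matrix of $L$ has good reduction $\wt M$, then $\pi A(L)$ is dual to $\ker M/W^-v_\psi$, and $\dim A(L)/\pi A(L)=\omega(f(L))-u$.
\end{proposition}

\begin{proof}
The map $M:W_J[\pi]\to W_I[\pi]$ preserves the plus parts. It acts on them by the plus block of $\wt M$, and on the quotients by the minus block. The minus block is surjective by (a). The group $U$ contains all the plus rows at the positions, and the small plus rows are independent by (b). Hence
\begin{equation}\label{eq:surj}
M(W_J[\pi])+U=W_I[\pi]\;.
\end{equation}

Proposition \ref{prop:matrix} shows that $\pi\Sel(\psi)\subset\Sel_0(\psi)$. Conversely, if $Mv=0$, write $v=\pi v'$. Then $Mv'\in W_I[\pi]$, and by \eqref{eq:surj} we can modify $v'$ by an element of $W_J[\pi]$ so that $Mv'\in U$. Thus $\Sel_0(\psi)=\pi\Sel(\psi)$, which is dual to $\pi A(L)$ by Lemma \ref{lem:sel}.

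It follows that $\Sel(\psi)/\pi\Sel(\psi)\simeq U\cap\im M$. Since $\Sel_0(\psi)$ is finite, $\im M$ is divisible of corank $|J|-1$ over $R$, so $(\im M)[\pi]$ has dimension $|J|-1$. By \eqref{eq:surj} and \eqref{eq:size},
\[
\dim(U\cap\im M)=\omega(f(L))+(|J|-1)-|I|=\omega(f(L))-u\;.\qedhere
\]
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Part (2) of Theorem \ref{thm:main} follows from \eqref{eq:count}, Lemma \ref{lem:typical}, and Propositions \ref{prop:good} and \ref{prop:genus}. We now prove part (1), and write $\nu(B)$ for its main term.

Fix a box and a pattern, and let $j_0$ be the minus column at the position $1$. The $j_0$th entry of $v_\psi$ is a unit. By deleting this column, we identify the graded matrices satisfying $Mv_\psi=0$, which carry $\mu$, with all graded matrices $M'$ of size $I\times(J\setminus\{j_0\})$. Then $\ker M/W^-v_\psi=\ker M'$. For a good reduction $M_0$, let $\Phi_{M_0}$ be the indicator function of the event
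\[
\wt M=M_0\quad\text{and}\quad\ker M'\text{ is dual to }B\;.
\]
If $\pi^nB=0$, this function depends only on $M$ modulo $\la^{2n+2}$.

\begin{lemma}\label{lem:haar}
For the Haar measure on the matrices reducing to $M_0$, the mean of $\Phi_{M_0}$ is $\nu(B)+O_B((\log X)^{-1/4})$.
\end{lemma}

\begin{proof}
By Definition \ref{def:good}(a), $M'$ has an invertible square submatrix which uses all the plus columns and all the minus rows. There remain $n$ minus columns, with $n\ge t-m-1$, and by \eqref{eq:size} there remain $n+u$ plus rows. The corresponding entries are independent and uniform in $\la R$, hence so are those of the Schur complement. Since $\la:W^-\to W^+$ is an isomorphism, the dual of $\ker M'$ is distributed as the quotient of $R^n$ by $n+u$ independent uniform vectors.

We conclude by the computation of Friedman and Washington \cite{FW}. The number of submodules of $R^n$ with quotient isomorphic to $B$ is $(1+O_B(\ell^{-n}))|B|^n/|\Aut_R(B)|$. The probability that the vectors generate a given one is $|B|^{-n-u}\prod_{u<i\le n+u}(1-\ell^{-i})$.
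\end{proof}

\begin{lemma}\label{lem:support}
Suppose that $e_\Xi$ occurs in the Fourier expansion of $\Phi_{M_0}$, where $\Xi$ has zero $j_0$th column, and that $\la\Xi\ne0$. Then $\Xi$ satisfies the hypothesis of Theorem \ref{thm:fourier} for some $k=O_B(1)$.
\end{lemma}

\begin{proof}
Let $k\ge1$ be maximal with $\Xi_0=\la^k\Xi\ne0$. For any square matrix $T$ over $\La$ such that $\la^kT$ is graded, the substitution $M'\mapsto(1+\la^kT)M'$ preserves the Haar measure and $\Phi_{M_0}$. On the support of $\Phi_{M_0}$ it multiplies $e_\Xi$ by the constant
\[
e\Bigl(\sum_{i,i'}T_{ii'}\,(\Xi_0M_0^{\,\mathrm t})_{ii'}\Bigr)\;,
\]
which must therefore equal $1$. The residue of $T_{ii'}$ is arbitrary when $\eps_i\eps_{i'}=(-1)^k$, and $\Xi_0M_0^{\,\mathrm t}$ is supported on these entries. Hence $\Xi_0M_0^{\,\mathrm t}=0$, that is, the rows of $\Xi_0$ lie in the right kernel of $M_0$. Multiplying $M'$ on the right shows in the same way that the columns of $\Xi_0$ lie in the left kernel.

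By Definition \ref{def:good}(b), $\Xi_0$ has a nonzero row at some position $a$. This row vanishes at $j_0$, so it is not a multiple of $v_\psi$. By (c), it is not flat on the positions different from $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
There are $\exp(O(\LL^2))$ reductions $M_0$, and each $\Phi_{M_0}$ has $\exp(O_B(\LL^2))$ Fourier coefficients, all bounded by $1$. By Lemma \ref{lem:support} and Theorem \ref{thm:fourier}, the terms with $\la\Xi\ne0$ make a negligible contribution to $\mu(\Phi_{M_0})$. The terms with $\la\Xi=0$ add up to the indicator function of $\wt M=M_0$, multiplied by the mean computed in Lemma \ref{lem:haar}. Up to a negligible error, we therefore have
\[
\sum_{M_0\text{ good}}\mu(\Phi_{M_0})=\bigl(\nu(B)+O_B((\log X)^{-1/4})\bigr)\,\mu(\wt M\text{ is good})\;.
\]
Sum this over the boxes and patterns, and divide by $\ell-1$. By Lemma \ref{lem:typical} and Propositions \ref{prop:good} and \ref{prop:genus}, up to $O_B(X(\log X)^{-\delta})$ the left side counts the fields with $f(L)\le X$ and $\pi A(L)\simeq B$, and the right side is $\nu(B)$ times the number of all fields with $f(L)\le X$. In view of \eqref{eq:count}, this proves the theorem.
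\end{proof}

For $\ell=3$ the theorem says that $3\Cl(L)[3^\infty]$ follows the Cohen--Lenstra distribution with parameter $u$. For $\ell=5$ we have $5R=\pi^2R$, so the $5$-rank of $A=A(L)$ is $\dim A/\pi A+\dim\pi A/\pi^2A$. The measure $\nu$ has total mass $1$, and the distribution of ranks under it is given in \cite{CL}. We deduce the following.

\begin{corollary}
Let $K\ne\Q(\sqrt5)$ and $j\ge0$, and write $\eta_n=\prod_{1\le i\le n}(1-5^{-i})$. The density of the fields $L\in\mathcal F_5(K)$ whose class group has $5$-rank $\omega(f(L))-u+j$ is
\[
5^{-j(j+u)}\,\frac{\eta_\infty}{\eta_j\,\eta_{j+u}}\;.
\]
\end{corollary}

For example, when $K$ is imaginary the densities for $j=0$ and $j=1$ are approximately $0.9504$ and $0.0495$.

\begin{remark}
The hypothesis on $K$ matters in two places besides \eqref{eq:count}. The decomposition \eqref{eq:fiber} requires $\z\notin K$. Lemma \ref{lem:haar} requires many inert admissible primes, and there are none when $K=\Q(\sqrt\ell)$ with $\ell\equiv1\pmod4$.
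\end{remark}

\end{document}
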